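# Unipotent orbits of quadratic points at polynomial times

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and results

Let $\Gamma$ be a lattice in $\mathrm{SL}_2(\mathbf R)$. The matrices
$$u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}$$
act on $X=\mathrm{SL}_2(\mathbf R)/\Gamma$ and define the horocycle flow. If $x\in X$ is not periodic for this flow, the sequence $u(n)x$ is uniformly distributed, by a theorem of Dani and Smillie [6]. Questions of Margulis [13] and Shah [19] ask whether this persists when $n$ is replaced by a polynomial in $n$ or by a power $n^c$; see also [8]. Venkatesh [20] gave a positive answer for compact $X$ and $c$ close to $1$, and the range of $c$ was enlarged in [7]. For integer polynomials, Bourgain's theorem [5] covers almost every $x$, and Katz [11] bounds the dimension of the exceptional set. Neither result applies to a prescribed point.

Even the density of $u(n^2)x$ is an open problem. Kanigowski and Radziwiłł [10], improving on [21], proved that every non-periodic orbit is dense at the times $n^c$ when $1<c<2$ and $X$ is not compact. Andritsch [1] extended their theorem to $\mathrm{SL}_2(\mathbf R)\times\mathrm{SL}_2(\mathbf R)$. He lists compact quotients and the squares as two problems beyond that method. We solve the density problem for points defined over a real quadratic field, for polynomials of any degree, on compact as well as non-compact arithmetic quotients.

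Fix a real quadratic field $K=\mathbf Q(\sqrt\Delta)\subset\mathbf R$, with non-trivial automorphism $\sigma$. Let $\mathcal D\subset \mathrm M_2(K)$ be a quaternion algebra over $\mathbf Q$ which spans $\mathrm M_2(K)$ over $K$, and let $\mathcal O$ be an order of $\mathcal D$. The elements of $\mathcal O$ of determinant one form a lattice $\mathcal O^1$ in $\mathrm{SL}_2(\mathbf R)$. The choice $\mathcal O=\mathrm M_2(\mathbf Z)$ gives the modular group. Division algebras give cocompact lattices, such as
$$\left\{\begin{pmatrix}a&b\\3b^\sigma&a^\sigma\end{pmatrix}\ ;\ a,b\in\mathbf Z[\sqrt2],\ aa^\sigma-3bb^\sigma=1\right\}.\tag{1.1}$$

**Theorem 1.** *Let $\Gamma$ be a subgroup of finite index in $\mathcal O^1$. Let $g\in\mathrm{SL}_2(\mathbf R)$ be a real multiple of a matrix with entries in $K$, and assume that $x=g\Gamma$ is not periodic for the horocycle flow.*

(i) *For every non-constant polynomial $P\in K[t]$, the sequence $(u(P(n))x)_{n\ge1}$ is dense in $X$.*

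(ii) *For every rational number $c>0$, the sequence $(u(n^c)x)_{n\ge1}$ is dense in $X$.*

The theorem applies to the identity coset of the lattice (1.1). For $\Gamma=\mathrm{SL}_2(\mathbf Z)$ it applies to $g=\left(\begin{smallmatrix}1&0\\ \xi&1\end{smallmatrix}\right)$, where $\xi$ is any real quadratic irrational. We know of no earlier example of a specified point of a compact quotient whose orbit is dense along the squares, nor of such an example on the modular surface with $\xi$ badly approximable.

Behind Theorem 1 lies a description of the closure of an arbitrary polynomial sequence over $K$. The model is Weyl's theorem, by which the closure of a polynomial sequence in a torus is a finite union of cosets of a subtorus. Leibman [12] extended it to nilmanifolds. In general homogeneous spaces, Shah [19], building on Ratner's work [18], showed that the closure of a polynomial trajectory in *continuous* time is homogeneous. At integer times a different group has to appear, since a trajectory with coefficients in $\mathbf Z$ then returns constantly to the same point of $\mathrm{SL}_N(\mathbf R)/\mathrm{SL}_N(\mathbf Z)$.

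**Definition.** Let $G\subset \mathrm{SL}_N$ be an algebraic group defined over $\mathbf Q$. A *polynomial map in $G$ over $K$* is a matrix $\theta(t)$ with entries in $K[t]$ and values in $G$, such that $\theta(0)=I$. We let $\sigma$ act on its coefficients and put
$$\eta(t)=\theta(t)\,\theta^\sigma(t)^{-1}.\tag{1.2}$$
We denote by $L=L(\theta)$ the group generated by the matrices $\eta(s)$, $s\in\mathbf C$.

We shall see that $L$ is a connected algebraic group defined over $\mathbf Q$. For any such group $H$, we write $H^+$ for the identity component of the Lie group $H(\mathbf R)$.

**Theorem 2.** *Let $\Gamma$ be a congruence subgroup of $G(\mathbf Z)$ and let $\theta$ be a polynomial map in $G$ over $K$. For $r\in\mathbf Z$, let $Y_r$ be the orbit of $\theta(r)\Gamma$ under $L^+$ in $G(\mathbf R)/\Gamma$. There is an integer $q\ge1$ with the following properties.*

(i) *The orbit $Y_r$ is closed, carries an $L^+$-invariant probability measure, and depends only on $r$ modulo $q$.*

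(ii) *For every positive multiple $m$ of $q$, the set of limit points of the sequence $(\theta(r+mn)\Gamma)_{n\ge1}$ is exactly $Y_r$.*

*In particular, the closure of $\{\theta(n)\Gamma\,;\,n\ge1\}$ is $Y_1\cup\dots\cup Y_q$.*

There is no restriction on $N$ or on the degree of $\theta$, and the values of $\theta$ need not generate a nilpotent group. For unipotent flows we obtain the following consequence.

**Theorem 3.** *Assume that $G$ is connected and equal to its commutator subgroup, for instance semisimple. Let $\Gamma$ be a congruence subgroup of $G(\mathbf Z)$, let $x=g\Gamma$ with $g\in G(K)$, and let $W$ be a nilpotent matrix with entries in $K$ in the Lie algebra of $G$. If $\{\exp(tW)x\,;\,t\in\mathbf R\}$ is dense in $G^+x$, then so is the sequence $(\exp(P(n)W)x)_{n\ge1}$, for every non-constant $P\in K[t]$.*

These results do not settle the questions of Margulis and Shah in full. The hypothesis on the field of definition is essential to the proofs, and the times which we construct are too sparse to give uniform distribution.

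The paper is arranged as follows. Section 2 studies the group $L$ and shows that a continuous trajectory of $\eta$ is dense in $Y_r$. The real task is to reach the points of this trajectory from integer times. In Section 3 we substitute for $t$ a Laurent polynomial $\nu(z)$ depending on two parameters. We then find a Laurent polynomial matrix $\gamma(z)$ such that $\theta(\nu(z))\gamma(z)$ has a limit as $z\to\infty$. In Section 4 we let $z$ run through suitable units of $K$, so that $\nu(z)$ is an integer and $\gamma(z)$ belongs to $\Gamma$. The limits depend continuously on the parameters, and they describe the trajectory of $\eta$ when one parameter tends to zero. Theorems 2, 3 and 1 are deduced in Sections 5, 6 and 7. The last section treats several polynomials at once.

The matrix $\gamma(z)$ comes from a Birkhoff factorization [2], and Lemma 4 is a form of the openness of the big cell in a loop group [15, Chapter 8]. We give a direct proof. O'Dorney [14] has recently used a related device, two-point Padé approximation, to explain patterns in the continued fractions of powers of ratios of Fibonacci numbers.

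Algebraic groups are identified with their complex points. A congruence subgroup of $G(\mathbf Z)$ is a subgroup containing all elements congruent to $I$ modulo some positive integer. A limit point of a sequence is the limit of a subsequence.

## 2. Groups generated by polynomial maps

In Sections 2 to 4 we fix $G$, a subgroup $\Gamma$ of finite index in $G(\mathbf Z)$, and a polynomial map $\theta$ in $G$ over $K$.

**Lemma 1.** *Let $\mathcal F$ be a finite set of polynomial maps in $G$ over $K$. Assume that for each $\varphi\in\mathcal F$, either $\varphi^\sigma$ or its inverse belongs to $\mathcal F$. Let $H$ be the group generated by the matrices $\varphi(s)$, with $\varphi\in\mathcal F$ and $s\in\mathbf C$.*

(i) *The group $H$ is a connected algebraic group defined over $\mathbf Q$, with no non-trivial character.*

(ii) *The matrices $\varphi(s)$ with $s$ real generate $H^+$.*

(iii) *For $b\in G(\mathbf Q)$, the $H^+$-orbit of $b\Gamma$ is closed and carries an invariant probability measure.*

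**Proof.** By [3, Proposition 2.2], the group $H$ is closed and connected, and is the image of a map
$$w(s_1,\dots,s_j)=\varphi_1(s_1)^{\pm1}\cdots\varphi_j(s_j)^{\pm1},\qquad \varphi_i\in\mathcal F .$$
The ideal of $H$ consists of the polynomials $F$ with $F\circ w=0$, so it is spanned by polynomials with coefficients in $K$. Let $F$ be one of these. Since $w^\sigma$ also takes values in $H$, we have $F\circ w^\sigma=0$, whence $F^\sigma\circ w=0$. Thus $H$ is defined over $\mathbf Q$. If $\chi$ is a character of $H$, each $\chi\circ\varphi$ is a polynomial without complex zeros, hence is constant and equal to $1$. This proves (i).

The differential of $w:\mathbf C^j\to H$ is surjective on a non-empty Zariski open set, which contains a real point. Therefore $w(\mathbf R^j)$ has interior points in $H(\mathbf R)$. The subgroup generated by the real values is then open in $H(\mathbf R)$. It is also path connected, which gives (ii).

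By the theorem of Borel and Harish-Chandra [4], a connected $\mathbf Q$-group without non-trivial characters has its integer points as a lattice in its real points. Hence $\Gamma$ meets $b^{-1}H^+b$ in a lattice. The orbit of the identity coset under $b^{-1}H^+b$ thus has finite volume, and is closed by [16, Theorem 1.13]. Translating by $b$ gives (iii). ∎

Since $\eta^\sigma=\eta^{-1}$, Lemma 1 applies to $\mathcal F=\{\eta\}$ and $H=L$. We next show that $\theta$ is rational modulo $L$. We use the theorem of Raghunathan and Ramanathan [17, Theorem 1.1]: *a torsor over the affine line $\mathbf A^1_k$, under a connected reductive $k$-group, which becomes trivial over a separable closure of $k$, is the pull-back of a torsor over $k$.*

**Lemma 2.** *There is a polynomial map $\rho$ in $G$ with rational coefficients such that, for all real $t$,*
$$\theta(t)\in L^+\rho(t)\quad\text{and}\quad\theta^\sigma(t)\in L^+\rho(t).\tag{2.1}$$

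**Proof.** The variety
$$E=\{(t,g)\in\mathbf A^1\times G\ ;\ g\in L\theta(t)\}$$
is defined over $K$. It equals its conjugate, because $L\theta(t)=L\theta^\sigma(t)$. So it is defined over $\mathbf Q$. Left multiplication makes $E$ an $L$-torsor over $\mathbf A^1_{\mathbf Q}$, which is trivialized over $K$ by the section $\theta$. Its fibre over $0$ contains the rational point $I$.

Let $V$ be the unipotent radical of $L$. By the theorem just quoted, the $L/V$-torsor $V\backslash E$ is constant. Its fibre over $0$ has a rational point, so it has a section over $\mathbf Q$. The inverse image of this section in $E$ is a $V$-torsor over $\mathbf A^1_{\mathbf Q}$. That torsor is trivial, since $V$ is an iterated extension of additive groups and the base is affine.

We thus obtain a matrix $\rho(t)$ with entries in $\mathbf Q[t]$ such that $\rho(t)\in L\theta(t)$ for all $t$. Multiplying on the left by $\rho(0)^{-1}\in L(\mathbf Q)$, we may assume that $\rho(0)=I$. Now $\theta\rho^{-1}$ and $\theta^\sigma\rho^{-1}$ are continuous maps from $\mathbf R$ to $L(\mathbf R)$ which take the value $I$ at $0$. Their values lie in $L^+$. ∎

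The only dynamical result that we need is the following case of [19, Theorem 1.1].

**Theorem** (Shah). *Let $M$ be a closed subgroup of $\mathrm{SL}_N(\mathbf R)$, let $\Lambda$ be a lattice in $M$, and let $\varphi:\mathbf R\to M$ have polynomial entries, with $\varphi(0)=I$. Then the closure of $\varphi(\mathbf R)\Lambda/\Lambda$ in $M/\Lambda$ is $F\Lambda/\Lambda$, for a closed subgroup $F$ containing $\varphi(\mathbf R)$.*

**Lemma 3.** *For every integer $r$, the orbit $Y_r$ is closed and carries an $L^+$-invariant probability measure. The points $\eta(s)\theta^\sigma(r)\Gamma$, with $s\in\mathbf R$, form a dense subset of $Y_r$.*

**Proof.** By (2.1), $Y_r$ is the $L^+$-orbit of $\rho(r)\Gamma$ and contains $\theta^\sigma(r)\Gamma$. The first assertion follows from Lemma 1 (iii). In particular, the stabilizer $\Lambda$ of $\theta^\sigma(r)\Gamma$ in $L^+$ is a lattice. Apply Shah's theorem with $M=L^+$ and $\varphi=\eta$. By Lemma 1 (ii), the group $F$ is the whole of $L^+$. ∎

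## 3. Factorization of Laurent polynomial matrices

Fix an integer $r$. For $(\alpha,\beta)\in\mathbf R^2$, put
$$\nu(z)=r+\alpha(z-1)+\beta(z^{-1}-1),\qquad A_-(z)=\theta(\nu(z)),\qquad A_+(z)=\theta^\sigma(\nu(z)).$$
We look for a matrix $\gamma(z)\in\mathrm M_N(\mathbf R[z,z^{-1}])$ satisfying
$$A_-\gamma\in\mathrm M_N(\mathbf R[z^{-1}]),\qquad A_+\gamma\in\mathrm M_N(\mathbf R[z]),\qquad\gamma(1)=I.\tag{3.1}$$

**Lemma 4.** *There is an open set $\Omega\subset\mathbf R^2$, containing the line $\alpha=0$, on which (3.1) has a unique solution. The exponents of $z$ in this solution are bounded independently of $(\alpha,\beta)$. Its coefficients are given by rational functions of $(\alpha,\beta)$, defined over $K$ and without poles on $\Omega$. For $\alpha=0$ we have*
$$\gamma(z)=\theta^\sigma(\nu(z))^{-1}\theta^\sigma(r).\tag{3.2}$$

**Proof.** The first two conditions in (3.1) say that the columns of $\gamma$ belong to $V_-\cap V_+$, where
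$$V_-=A_-^{-1}\,\mathbf R[z^{-1}]^N,\qquad V_+=A_+^{-1}\,\mathbf R[z]^N .$$
Let $d$ bound the degrees of the entries of $\theta$ and $\theta^{-1}$. The matrix $z^dA_+^{-1}$ has entries in $\mathbf R[z]$ and determinant $z^{Nd}$. Hence $V_+$ is a real subspace of codimension $Nd$ in $z^{-d}\mathbf R[z]^N$. In the same way, $V_-$ has codimension $Nd$ in $z^{d}\mathbf R[z^{-1}]^N$.

Let $S$ be the space of vectors of Laurent polynomials with exponents between $-d$ and $d$. It has dimension $N(2d+1)$ and contains $V_-\cap V_+$. Each of $V_-\cap S$ and $V_+\cap S$ has codimension at most $Nd$ in $S$. Therefore, for all $(\alpha,\beta)$,
$$\dim(V_-\cap V_+)\ge N.\tag{3.3}$$

Consider the linear map on $S$ given by
$$Tv=\big([A_-v]_{>0},\ [A_+v]_{<0},\ v(1)\big),$$
where the brackets retain the terms with positive, respectively negative, exponents. In monomial bases, $T$ is a matrix of fixed size whose entries are polynomials in $\alpha,\beta$ with coefficients in $K$. Let $\Omega$ be the open set where $T$ is injective, that is, where $\det(T^{\mathsf t}T)\ne0$.

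On $\Omega$, the map $v\mapsto v(1)$ from $V_-\cap V_+$ to $\mathbf R^N$ is injective, hence bijective by (3.3). So (3.1) has a unique solution. If $e_1,\dots,e_N$ is the standard basis, its $j$-th column is the solution of $Tv=(0,0,e_j)$, namely
$$v=(T^{\mathsf t}T)^{-1}T^{\mathsf t}(0,0,e_j).$$
This formula gives the assertion on the coefficients.

Finally, suppose that $\alpha=0$. Then $A_-$ and $A_+$ both belong to $\mathrm{SL}_N(\mathbf R[z^{-1}])$, and $V_-=\mathbf R[z^{-1}]^N$. For $v\in V_-\cap V_+$, the vector $A_+v$ is a polynomial both in $z$ and in $z^{-1}$. It is therefore constant, equal to $\theta^\sigma(r)v(1)$. This shows that $T$ is injective and proves (3.2). ∎

For a Laurent polynomial $f$ with coefficients in $K$, or a matrix of such polynomials, put $f^*(z)=f^\sigma(z^{-1})$. We say that $f$ is *symmetric* when $f^*=f$. A *symmetric loop in $G$* is a matrix $\gamma(z)$ with entries in $K[z,z^{-1}]$, satisfying $\gamma^*=\gamma$, whose values on $\mathbf C^\times$ lie in $G$.

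**Lemma 5.** *For $(\alpha,\beta)\in\Omega$, the solution $\gamma$ of (3.1) takes its values in $G$. If moreover $\alpha\in K$ and $\beta=\alpha^\sigma$, then $\nu$ is symmetric and $\gamma$ is a symmetric loop in $G$.*

**Proof.** Put $B_\pm=A_\pm\gamma$. The determinant $\det\gamma=\det B_-=\det B_+$ is a polynomial in $z$ and in $z^{-1}$, so it equals $\det\gamma(1)=1$. Thus $B_+\in\mathrm{SL}_N(\mathbf R[z])$ and $B_-\in\mathrm{SL}_N(\mathbf R[z^{-1}])$.

Let $H\subset G$ be the group attached by Lemma 1 to $\{\theta,\theta^\sigma\}$. By Chevalley's theorem [3, Theorem 5.1], it is the stabilizer of a line in an algebraic representation $\pi$ of $\mathrm{SL}_N$. Having no non-trivial character, it is the stabilizer of a non-zero vector $w$ on that line. Since $A_\pm(z)\in H$, we get
$$\pi(\gamma(z)^{-1})w=\pi(B_-(z)^{-1})w=\pi(B_+(z)^{-1})w .$$
Again this is a polynomial in both $z$ and $z^{-1}$. It equals its value $w$ at $z=1$, so that $\gamma(z)\in H$.

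Now let $\alpha\in K$ and $\beta=\alpha^\sigma$. Then $\nu^*=\nu$, and $\gamma$ has coefficients in $K$ by Lemma 4. The ring automorphism $f\mapsto f^*$ exchanges $A_-$ with $A_+$, and $K[z]$ with $K[z^{-1}]$. Hence $\gamma^*$ also solves (3.1), and uniqueness gives $\gamma^*=\gamma$. ∎

By (3.1) and Lemma 5, the limit
$$\Phi(\alpha,\beta)=\lim_{z\to+\infty}\theta(\nu(z))\,\gamma(z)\tag{3.4}$$
exists in $G(\mathbf R)$. It is the constant term of $A_-\gamma$. Lemma 4 shows that $\Phi$ is continuous on $\Omega$ and that
$$\Phi(0,\beta)=\eta(r-\beta)\,\theta^\sigma(r).\tag{3.5}$$

## 4. Construction of limit points

Let $\mathbf Z_K$ be the ring of integers of $K$. Fix a unit $\varepsilon>1$ of $\mathbf Z_K$ with $\varepsilon^\sigma=\varepsilon^{-1}$.

**Lemma 6.** *Let $f\in K[z,z^{-1}]$ be symmetric. Then $f(\varepsilon^k)$ is rational for all $k\in\mathbf Z$. For every integer $m\ge1$, there is an integer $k_0\ge1$ such that $f(\varepsilon^k)-f(1)\in m\mathbf Z$ whenever $k_0$ divides $k$.*

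**Proof.** The conjugate of $f(\varepsilon^k)$ is $f^\sigma(\varepsilon^{-k})=f(\varepsilon^k)$. Choose an integer $\delta\ge1$ such that $\delta f$ has coefficients in $\mathbf Z_K$, and let $k_0$ be the order of $\varepsilon$ modulo $m\delta$. When $k_0$ divides $k$, we have $f(\varepsilon^k)-f(1)\in m\mathbf Z_K\cap\mathbf Q=m\mathbf Z$. ∎

**Definition.** The group $\Gamma$ is *admissible* if, for every symmetric loop $\gamma$ in $G$ with $\gamma(1)=I$, there is an integer $k_0\ge1$ such that $\gamma(\varepsilon^k)\in\Gamma$ whenever $k_0$ divides $k$.

Applying Lemma 6 to the entries of $\gamma$, we see that congruence subgroups are admissible.

**Lemma 7.** *Assume that $\Gamma$ is admissible. Let $r$ and $m\ge1$ be integers. Every point of $Y_r$ is a limit point of the sequence $(\theta(r+mn)\Gamma)_{n\ge1}$.*

**Proof.** Let $Z$ be the set of limit points. It is closed.

Take $\alpha\in K$ with $\alpha>0$ and $(\alpha,\alpha^\sigma)\in\Omega$, and let $\nu$ and $\gamma$ correspond to this pair. By Lemmas 5 and 6 and by admissibility, there is an integer $k_0\ge1$ such that
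$$\nu(\varepsilon^k)\in r+m\mathbf Z\quad\text{and}\quad\gamma(\varepsilon^k)\in\Gamma$$
for all multiples $k$ of $k_0$. Let $k$ tend to $+\infty$ through these multiples. The integers $\nu(\varepsilon^k)$ tend to $+\infty$, because $\alpha>0$. By (3.4),
$$\theta(\nu(\varepsilon^k))\,\Gamma=\theta(\nu(\varepsilon^k))\,\gamma(\varepsilon^k)\,\Gamma\longrightarrow\Phi(\alpha,\alpha^\sigma)\,\Gamma .$$
Thus $\Phi(\alpha,\alpha^\sigma)\Gamma\in Z$.

The pairs $(\alpha,\alpha^\sigma)$ with $\alpha\in K$ are dense in $\mathbf R^2$, and $\Omega$ is a neighbourhood of the line $\alpha=0$. For any real $s$, the pairs used above therefore accumulate at $(0,r-s)$. The continuity of $\Phi$ and (3.5) give
$$\eta(s)\,\theta^\sigma(r)\,\Gamma\in Z\qquad(s\in\mathbf R).$$
By Lemma 3, these points are dense in $Y_r$. ∎

## 5. Proof of Theorem 2

Suppose that $\Gamma$ contains the elements of $G(\mathbf Z)$ congruent to $I$ modulo $q_0$. With $\rho$ as in Lemma 2, write
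$$\rho(s)^{-1}\rho(t)=I+(t-s)R(s,t),\qquad R\in\mathrm M_N(\mathbf Q[s,t]).$$
Let $q$ be the product of $q_0$ and a common denominator of the coefficients of $R$. For integers $n\equiv r\pmod q$, we get $\rho(n)\Gamma=\rho(r)\Gamma$. Hence $Y_n=Y_r$ by (2.1). Together with Lemma 3, this proves (i).

If $q$ divides $m$, all the points $\theta(r+mn)\Gamma$ lie in the closed set $Y_r$, and so do their limit points. Lemma 7 gives the opposite inclusion. This proves (ii). ∎

## 6. Unipotent flows

For a polynomial reparametrization of a unipotent flow, the group $L$ is determined by the following lemma.

**Lemma 8.** *Let $G$ be connected and equal to its commutator subgroup. Let $W$ be a nilpotent matrix with entries in $K$, and assume that $G$ is generated by $U=\exp(\mathbf CW)$ and $U'=\exp(\mathbf CW^\sigma)$. Let $P\in K[t]$ be non-constant with $P(0)=0$, and put $\theta(t)=\exp(P(t)W)$. Then $L(\theta)=G$.*

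**Proof.** We have $L\theta(s)=L\theta^\sigma(s)$ for all complex $s$. Since $P$ and $P^\sigma$ take every complex value, it follows that $LU=LU'$. This set is stable under right multiplication by $U$ and by $U'$, so it equals $G$. In other words, $U$ acts transitively on the variety $L\backslash G$.

Suppose that $L\neq G$. Then $L\cap U$ is a proper algebraic subgroup of $U\simeq\mathbf C$, hence is trivial. So $L\backslash G$ is isomorphic to the affine line. The automorphism group of the affine line is solvable, while $G$ equals its commutator subgroup. Therefore $G$ acts trivially on $L\backslash G$, which contradicts transitivity. ∎

We can now prove Theorem 3. Replacing $W$ by $g^{-1}Wg$ and translating by $g^{-1}$, we may assume that $g=I$. Translating by $\exp(-P(0)W)$, we may also assume that $P(0)=0$.

Let $H$ be the group generated by $U$ and $U'$. Apply Lemma 1 to the maps $\exp(tW)$ and $\exp(tW^\sigma)$. The $H^+$-orbit of $x$ is closed and contains the orbit of the flow. The hypothesis then gives $G^+\subset H^+\Gamma$. Since $\Gamma$ is countable, $H$ and $G$ have the same dimension, and thus $H=G$. Lemma 8 yields $L=G$, and Lemma 7, with $r=0$ and $m=1$, completes the proof. ∎

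## 7. Horocycle flows

We return to the setting of Theorem 1. Identify $\mathcal D\otimes\mathbf C$ with $\mathrm M_2(\mathbf C)$. Left multiplication, written in a $\mathbf Z$-basis of $\mathcal O$, embeds $\mathrm{SL}_2(\mathbf C)$ in $\mathrm{SL}_4$ as a $\mathbf Q$-group $G$ with
$$G(\mathbf Z)=\mathcal O^1,\qquad G(K)=\mathrm{SL}_2(K),\qquad G(\mathbf R)=\mathrm{SL}_2(\mathbf R).$$
We keep working with $2\times2$ matrices. Galois conjugation then becomes the automorphism $\tau=1\otimes\sigma$ of $\mathrm M_2(K)=\mathcal D\otimes K$, whose fixed ring is $\mathcal D$. A symmetric loop is a Laurent polynomial $\gamma(z)=\sum\gamma_iz^i$ of determinant $1$, with $\gamma_i\in\mathrm M_2(K)$ and $\gamma_{-i}=\gamma_i^\tau$.

### 7.1. Subgroups of finite index

The next lemma removes the congruence assumption. Its proof adapts the classical factorization of polynomial loops into homomorphisms; compare [15].

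**Lemma 9.** *Every subgroup of finite index in $\mathcal O^1$ is admissible.*

**Proof.** Call a symmetric loop $\gamma$ *good* if, for each subgroup $\Gamma$ of finite index in $\mathcal O^1$, we have $\gamma(1)^{-1}\gamma(\varepsilon^k)\in\Gamma$ for all multiples $k$ of some positive integer. Good loops form a group, because $G(\mathbf Q)$ commensurates $\mathcal O^1$. Constant symmetric loops are good. We show that all symmetric loops are good.

If $\gamma(z^2)$ is good, so is $\gamma(z)$. It is thus enough to treat loops whose exponents all have the same parity. We use induction on the largest exponent $d$, and assume that $d\ge1$. Since $\det\gamma=1$, the matrices $\gamma_d$ and $\gamma_{-d}$ have rank one. Let $\ell$ and $\ell'$ be their kernels in $K^2$.

Suppose first that $\ell\ne\ell'$. The projector $e$ onto $\ell$ along $\ell'$ is the only matrix satisfying $\gamma_de=0$ and $\gamma_{-d}(I-e)=0$. Applying $\tau$ to these equations gives $e^\tau=I-e$. Hence
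$$c(z)=ze+z^{-1}(I-e)$$
is a symmetric loop. We have $c(\varepsilon^k)=c(\varepsilon)^k$, and some positive power of $c(\varepsilon)$ lies in $\mathcal O^1$ by Lemma 6. So $c$ is good. The exponents of $\gamma c$ all have the parity of $d+1$, and its coefficient of $z^{d+1}$ is $\gamma_de=0$. By induction $\gamma c$ is good, and therefore so is $\gamma$.

Suppose next that $\ell=\ell'$. The non-zero proper left ideal $\mathrm M_2(K)\gamma_d=\mathrm M_2(K)\gamma_{-d}$ is stable under $\tau$, so it is spanned by elements of $\mathcal D$. Thus $\mathcal D$ is not a division algebra, and we may identify it with $\mathrm M_2(\mathbf Q)$. The line $\ell$ is then rational. After multiplying $\gamma$ on the right by an element of $\mathrm{SL}_2(\mathbf Q)$, we may assume that $\ell$ is the first coordinate axis.

The first column of $\gamma$ now has largest exponent $d'$ with $0\le d'<d$, and the second has largest exponent $d$. Since $d+d'>0$ and $\det\gamma=1$, the leading coefficient of the second column is $\kappa$ times that of the first, for some $\kappa\in K$. Put
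$$f(z)=\kappa z^{d-d'}+\kappa^\sigma z^{d'-d}.$$
Every subgroup of finite index in $\mathcal O^1$ contains $u(m\mathbf Z)$ for some $m\ge1$. By Lemma 6, the symmetric loop $u(f(z))$ is therefore good. The exponents of $\gamma(z)u(-f(z))$ are smaller than $d$, and they share the same parity because $d-d'$ is even. Again we conclude by induction. ∎

### 7.2. Proof of Theorem 1

Write $g^{-1}u(t)g=I+tW$. The matrix $W$ is nilpotent, non-zero, and has entries in $K$.

We claim that $W^\tau$ is not proportional to $W$. Otherwise, one of the matrices $W+W^\tau$ and $\sqrt\Delta\,(W-W^\tau)$ is a non-zero element of $\mathcal D$ proportional to $W$. Some non-zero multiple $W_0$ of it lies in $\mathcal O$, and some positive power of $I+W_0$ lies in $\Gamma$. Then $x$ is periodic, contrary to the hypothesis.

The kernels of $W$ and $W^\tau$ are therefore distinct. In a basis adapted to them,
$$W=\begin{pmatrix}0&a\\0&0\end{pmatrix},\qquad W^\tau=\begin{pmatrix}0&0\\b&0\end{pmatrix},\qquad ab\ne0.\tag{7.1}$$
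The two corresponding unipotent groups generate $\mathrm{SL}_2(\mathbf C)$. Put $\theta(t)=I+(P(t)-P(0))W$. By Lemma 8 we have $L(\theta)=G$. By Lemmas 7 and 9, the sequence $\theta(n)\Gamma$ is dense in $X$. Assertion (i) follows, since
$$u(P(n))\,x=u(P(0))\,g\,\theta(n)\Gamma .$$
For (ii), write $c=i/j$ with positive integers $i$ and $j$. Restrict $n$ to $j$-th powers and apply (i) to $P(t)=t^i$. ∎

For the modular group, the theorem has the following Diophantine consequence.

**Corollary.** *Let $\xi$ be a real quadratic irrational and let $P\in\mathbf Z[t]$ be non-constant. The points*
$$\big(q+P(n)(q\xi+p),\ q\xi+p\big),$$
*where $n\ge1$ and $p,q$ are coprime integers, are dense in $\mathbf R^2$.*

**Proof.** Take $K=\mathbf Q(\xi)$ and $g=\left(\begin{smallmatrix}1&0\\ \xi&1\end{smallmatrix}\right)$. The point $g\,\mathrm{SL}_2(\mathbf Z)$ is not periodic, because $\xi$ is irrational. By Theorem 1, the matrices $u(P(n))g\gamma$, with $\gamma\in\mathrm{SL}_2(\mathbf Z)$, are dense in $\mathrm{SL}_2(\mathbf R)$. Their first columns are the points in the statement. ∎

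## 8. Simultaneous density

Let $T$ be a minimal and weakly mixing homeomorphism of a compact metric space $X$. Let $P_1,\dots,P_h$ be distinct non-constant integer polynomials vanishing at $0$. Huang, Shao and Ye [9] proved that the points $(T^{P_1(n)}x,\dots,T^{P_h(n)}x)$ are dense in $X^h$ for a residual set of $x$. At quadratic points of the horocycle flow, we can decide exactly when such density holds.

**Theorem 4.** *Let $X$ and $x$ be as in Theorem 1, and let $P_1,\dots,P_h\in\mathbf Q[t]$ be non-constant. The sequence*
$$\big(u(P_1(n))x,\dots,u(P_h(n))x\big)_{n\ge1}$$
*is dense in $X^h$ if and only if none of the polynomials $P_i+P_j$ and $P_i-P_j$, with $i<j$, is constant.*

**Remark.** In particular, $(u(n)x,u(n^2)x,\dots,u(n^h)x)$ is dense in $X^h$ for every $h$. On the other hand, $(u(n^2)x,u(-n^2)x)$ is never dense in $X^2$ at such a point.

**Proof of Theorem 4.** After a translation in each factor, we may assume that $P_i(0)=0$ and study the sequence $\theta(n)\Gamma^h$, where
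$$\theta=(\theta_1,\dots,\theta_h),\qquad\theta_i(t)=I+P_i(t)W .$$
This is a polynomial map in $G^h$ over $K$, and $\Gamma^h$ is admissible by Lemma 9. The condition of the theorem now says that the polynomials $P_i^2$ are pairwise distinct.

Assume this condition. By Lemma 7, it suffices to prove that $L=L(\theta)$ equals $G^h$. By Section 7.2, $L$ projects onto each factor.

Suppose that $L$ does not project onto the product of two factors $i\ne j$. Since $\mathfrak{sl}_2(\mathbf C)$ is simple, the Lie algebra of this projection is the graph of an automorphism, which is necessarily inner. As $L$ is connected, the components $\eta_i(s)$ and $\eta_j(s)$ of $\eta(s)$ are then conjugate for all $s$. But (7.1) gives
$$\operatorname{tr}\eta_i(s)=\operatorname{tr}\big((I+P_i(s)W)(I-P_i(s)W^\tau)\big)=2-ab\,P_i(s)^2 .$$
Hence $P_i^2=P_j^2$, a contradiction.

So $L$ projects onto every pair of factors. Fix $i$, and for $j\ne i$ let $L_j$ be the kernel of the $j$-th projection on $L$. Each $L_j$ is normal in $L$ and projects onto the $i$-th factor. An iterated commutator of these subgroups is contained in all of them. It still projects onto the $i$-th factor, because $G$ equals its commutator subgroup. Thus $L$ contains the $i$-th factor for every $i$, and $L=G^h$.

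Conversely, suppose that $P_j=\pm P_i$ for some $i\ne j$. Put $c=I$ in the case of the plus sign, and $c=\sqrt\Delta\,(WW^\tau-W^\tau W)$ in the case of the minus sign. Then $c^\tau=c$, and (7.1) shows that $c$ is invertible and that $\theta_j=c\,\theta_ic^{-1}$. The map $(\theta_i,\theta_j)$ and its Galois conjugate both take values in the three-dimensional group $\{(y,cyc^{-1})\,;\,y\in G\}$. By Lemma 1, the projection of our sequence to the factors $i$ and $j$ lies in a closed orbit of dimension at most $3$. It is not dense in $X^2$. ∎

## References

[1] K. Andritsch, *Density of almost squares of horospherical orbits in non-uniform quotients of $\mathrm{SL}_2(\mathbf R)\times\mathrm{SL}_2(\mathbf R)$*, arXiv:2609.24752.

[2] G. D. Birkhoff, *A theorem on matrices of analytic functions*, Math. Ann. **74** (1913), 122–133.

[3] A. Borel, Linear Algebraic Groups, second edition. Graduate Texts in Math., vol. 126, Springer, 1991.

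[4] A. Borel and Harish-Chandra, *Arithmetic subgroups of algebraic groups*, Ann. of Math. **75** (1962), 485–535.

[5] J. Bourgain, *Pointwise ergodic theorems for arithmetic sets*, Publ. Math. IHÉS **69** (1989), 5–45.

[6] S. G. Dani and J. Smillie, *Uniform distribution of horocycle orbits for Fuchsian groups*, Duke Math. J. **51** (1984), 185–194.

[7] L. Flaminio, G. Forni and J. Tanis, *Effective equidistribution of twisted horocycle flows and horocycle maps*, Geom. Funct. Anal. **26** (2016), 1359–1448.

[8] A. Gorodnik, *Open problems in dynamics and related fields*, J. Mod. Dyn. **1** (2007), 1–35.

[9] W. Huang, S. Shao and X. Ye, *Topological correspondence of multiple ergodic averages of nilpotent group actions*, J. Anal. Math. **138** (2019), 687–715.

[10] A. Kanigowski and M. Radziwiłł, *Density of orbits of horocycle flows at sub-quadratic polynomial times*, arXiv:2510.21964.

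[11] A. Katz, *On mixing and sparse ergodic theorems*, J. Mod. Dyn. **17** (2021), 1–32.

[12] A. Leibman, *Pointwise convergence of ergodic averages for polynomial sequences of translations on a nilmanifold*, Ergodic Theory Dynam. Systems **25** (2005), 201–213.

[13] G. A. Margulis, *Problems and conjectures in rigidity theory*, in Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000, 161–174.

[14] E. M. O'Dorney, *Two-point Padé approximation and patterns in continued fractions for $(F_{n+1}/F_n)^k$*, arXiv:2611.01029.

[15] A. Pressley and G. Segal, Loop Groups. Oxford University Press, 1986.

[16] M. S. Raghunathan, Discrete Subgroups of Lie Groups. Springer, 1972.

[17] M. S. Raghunathan and A. Ramanathan, *Principal bundles on the affine line*, Proc. Indian Acad. Sci. Math. Sci. **93** (1984), 137–145.

[18] M. Ratner, *Raghunathan's topological conjecture and distributions of unipotent flows*, Duke Math. J. **63** (1991), 235–280.

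[19] N. A. Shah, *Limit distributions of polynomial trajectories on homogeneous spaces*, Duke Math. J. **75** (1994), 711–732.

[20] A. Venkatesh, *Sparse equidistribution problems, period bounds and subconvexity*, Ann. of Math. **172** (2010), 989–1094.

[21] C. Zheng, *On the density of some sparse horocycles*, arXiv:2108.08567.
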